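\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\osM}{\overline{\mathscr{M}}^{\mathrm K}}
\newcommand{\ofM}{\overline{\mathfrak{M}}^{\mathrm K}}
\newcommand{\DK}{\Delta^{\mathrm K}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gr}{gr}

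\title{K-stability and birational models of moduli of Fano--K3 pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ascher, DeVleming and Liu described the K-moduli spaces of pairs $(\bP^3,cS)$, with $S$ a quartic surface, by section rings on the moduli space of K3 surfaces. We extend the description by section rings to anticanonical pairs in all $89$ families of smooth Fano threefolds of volume at least $14$, and show that it fails in volume $12$. This realizes Hassett--Keel--Looijenga models for K3 surfaces of degrees $6$, $10$ and $22$ as normalized K-moduli spaces. The key step is that, in volume at least $14$, the threefold underlying any K-semistable degeneration is Gorenstein, whatever the coefficient $c$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A K3 surface $S$ that is an anticanonical divisor on a Fano threefold $X$ can be degenerated together with $X$. K-stability selects a preferred degeneration of $(X,cS)$, and so produces projective moduli spaces that depend on a coefficient $c\in(0,1)$. A basic question is whether these spaces can be recovered from the pairs in which $S$ is a K3 surface.

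For quartic surfaces the answer is given by Ascher, DeVleming and Liu \cite[Theorem 1.1]{ADL21}. The K-moduli space of $(\bP^3,cS)$ is $\Proj R(\sF_4,c\lambda+(1-c)\DK)$, where $\sF_4$ is the moduli space of quartic K3 surfaces, $\lambda$ is the Hodge bundle, and $\DK$ is a Heegner divisor. For $c$ close to $1$ it is a small modification of the Baily--Borel compactification. Their proof constructs the K-polystable replacement of every stratum in Shah's GIT classification of quartics. It emerges at the end that only four threefolds occur, all of them Gorenstein.

In this paper, we prove the Gorenstein property directly, with no classification of degenerations. As a result, the description by section rings extends from $\bP^3$ to $89$ of the $105$ families of smooth Fano threefolds.

We use the following notation. Fix a deformation family of smooth Fano threefolds of volume $V=(-K_X)^3$. Let $\osM_c$ be the closure, in the K-moduli stack, of the locus of pairs $(X,cS)$ with $X$ in the family and $S\in|-K_X|$ smooth. Let $\ofM_c$ be the \emph{normalization} of its good moduli space. Let $c_0<1$ be the infimum of the coefficients for which it is non-empty. Thus $c_0=0$ if the family has a K-semistable member.

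For $0<\epsilon\ll1$, let $\sP\subset\ofM_{1-\epsilon}$ be the open set of plt pairs, that is, of pairs in which $X$ is klt and $S$ is a K3 surface with du Val singularities. Every plt degeneration with $-K_X$ ample appears here, so $\sP$ involves no stability condition. Let $\lambda$ be the Hodge bundle of the surfaces $S$. Let $\DK$ be $\frac1{4V}$ times the CM line bundle of the threefolds $X$.

\begin{thm}\label{main:Kmod}
Assume $V\geq14$, and let $c\in(c_0,1)\cap\bQ$.
\begin{enumerate}
\item For every pair $(X,S)$ in $\osM_c$, the threefold $X$ is Gorenstein canonical.
\item The section ring $R(\sP,c\lambda+(1-c)\DK)$ is finitely generated, and
\[
\ofM_c\cong\Proj R(\sP,c\lambda+(1-c)\DK).
\]
Under this isomorphism $\cO(1)$ is a positive multiple of the log CM line bundle.
\item If $c$ is a wall, then $\ofM_{c-\epsilon}\to\ofM_c$ is small. Thus lowering the coefficient never creates a divisor.
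\end{enumerate}
The bound on $V$ is optimal: (1) and (2) fail for the products of $\bP^1$ with del Pezzo surfaces of degree $2$, which have $V=12$.
\end{thm}

Four families have $b_2=1$ and $b_3=0$, namely $\bP^3$, the quadric $Q$, the quintic del Pezzo threefold $V_5$, and the threefolds $V_{22}$. For these, $\sP$ is a moduli space $\sF_{2d}$ of polarized K3 surfaces. We write $\sF_{2d}^*$ for its Baily--Borel compactification.

\begin{thm}\label{main:HKL}
Consider the family of $\bP^3$, $Q$, $V_5$ or $V_{22}$, and let $2d=4$, $6$, $10$ or $22$ respectively.
\begin{enumerate}
\item For every $c\in(0,1)\cap\bQ$ we have $\ofM_c\cong\Proj R(\sF_{2d},c\lambda+(1-c)\DK)$.
\item The Hodge bundle on $\ofM_{1-\epsilon}$ is semiample with ample model $\sF_{2d}^*$. The morphism $\ofM_{1-\epsilon}\to\sF_{2d}^*$ is small, and it is the $\bQ$-Cartierization of $\DK$.
\end{enumerate}
\end{thm}

In degree $6$ we compute $\DK$. Let $H_1,H_2,H_3\subset\sF_6$ be the unigonal, hyperelliptic and trigonal divisors. Let $h_i$ be the multiple of $H_i$ whose pullback to the period domain is reduced.

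\begin{thm}\label{main:six}
On $\sF_6$ we have $\DK=\frac52h_1+h_2+\frac18h_3$. The natural birational map from $\ofM_c$ to the GIT quotient of $|\cO_Q(3)|$ by $\mathrm{SO}(5)$ is an isomorphism if and only if $c\leq\frac19$.
\end{thm}

These results generalize parts (2) and (3) of \cite[Theorem 1.1]{ADL21}, and give the analogue of part (1) in degree $6$. We do not list the walls, as part (4) of that theorem does for quartics. Nor do we express $\DK$ in terms of Heegner divisors in degrees $10$ and $22$.

All three theorems rest on the following one, which includes the case $c=0$.

\begin{thm}\label{main:Gor}
Let $X$ be a $\bQ$-Gorenstein smoothable $\bQ$-Fano threefold with $(-K_X)^3\geq14$. Suppose that $(X,cS)$ is K-semistable for some $S\in|-K_X|$ and some $c\in[0,1)\cap\bQ$. Then $X$ is Gorenstein canonical.
\end{thm}

\subsection*{Sketch of proofs}
If $X$ is not Gorenstein, Riemann--Roch shows that it is not canonical. Then some divisor over $X$ is a non-klt place of every anticanonical divisor. The boundary $cS$ cannot help to stabilize $X$ along such a place, so it suffices to find one that destabilizes $X$. In Section \ref{sec:Gor} we find it by studying the anticanonical map. Convex geometry and adjunction reduce the possible images to del Pezzo varieties and rational normal scrolls, which we exclude in turn.

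In Section \ref{sec:proofs} we combine Theorem \ref{main:Gor} with the general elephant theorem. It follows that non-plt pairs have codimension at least two in every $\osM_c$. Ampleness of the CM line bundle then gives Theorem \ref{main:Kmod}.

\subsection*{Prior and related works}
The Hassett--Keel--Looijenga program is due to Laza and O'Grady \cite{LO19}, building on Looijenga \cite{Loo03}. Its degree $6$ version has been pursued by Greer, Laza, Li, Si and Tian, and the expectation that K-moduli spaces realize it is not ours. The passage from birational contractions to section rings follows \cite[Theorem 9.4]{ADL19} and \cite{ADL21}.

For $c=0$ and $V\geq20$, Theorem \ref{main:Gor} was proved by Liu and Zhao \cite{LZ24} using local volumes. For pairs, the local volume bound carries a factor $(1-c)^3$, and we argue globally instead. Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ26} embed the moduli of plt pairs with $X$ a K-semistable $V_{22}$ into $\sF_{22}$. We need a comparison of this kind for normalized coarse spaces, and include a proof. The model of the anticanonical system used in Section \ref{sec:Gor} is Alexeev's \cite{Ale94}.

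\section{Preliminaries on K-stability and K-moduli}

We work over $\bC$ and follow \cite{KM98,Kol13} for singularities of pairs.

\subsection{Volume estimates}
Let $X$ be a $\bQ$-Fano threefold of volume $V$. We write $L$ for the pullback of $-K_X$ to any birational model. A prime divisor $E$ over $X$ has a log discrepancy $A(E)$, a pseudo-effective threshold $T_X(E)$, and an expected vanishing order
\[
S_X(E)=\frac1V\int_0^\infty\vol(L-sE)\,ds\ \geq\ \frac14T_X(E).
\]
If $S\in|-K_X|$ and $(X,cS)$ is K-semistable, then by \cite{Fuj19,Li17}
\begin{equation}\label{eq:FL}
A(E)\geq c\ord_ES+(1-c)S_X(E).
\end{equation}

\begin{defn}
We say that $E$ has \emph{area at least $\alpha$ at $t$} if, for $m$ sufficiently divisible, $H^0(X,-mK_X)$ has a subspace of dimension at least $\frac12\alpha m^2-O(m)$ whose non-zero elements vanish along $E$ to order exactly $mt$.
\end{defn}

\begin{lem}\label{lem:convex}
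Put $N(s)=V-\vol(L-sE)$.
\begin{enumerate}
\item If $S_X(E)\leq t$, then $\vol(L-tE)\leq\frac{37}{64}V$.
\item If $E$ has area at least $\alpha>0$ at $t$, then
\[
V\,(S_X(E)-t)\geq\int_t^\infty\vol(L-sE)\,ds-\frac{N(t)^2}{4\alpha}.
\]
In particular $S_X(E)\geq t-\frac{V}{4\alpha}$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the Okounkov body of $L$ for a flag that starts with $E$ \cite{LM09}. The part of it where $x_1\leq s$ has volume $N(s)/6$, and its barycenter has $x_1=S_X(E)$. By Gr\"unbaum's inequality \cite{Gru60}, a half-space containing the barycenter contains at least $\frac{27}{64}$ of the volume. This gives (1).

For (2) we must show $\int_0^tN\leq N(t)^2/4\alpha$, and we may assume $N(t)>0$. The slice $x_1=t$ has area at least $\alpha/2$, so the left derivative of $N$ at $t$ is at least $3\alpha$. By Brunn--Minkowski, $N^{1/3}$ is concave where it is positive. Hence for $s\leq t$
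\[
N(s)\leq N(t)\max\{0,\,1-(t-s)\alpha/N(t)\}^3 ,
\]
and we integrate.
\end{proof}

\subsection{Pencils}
Let $Z\to X$ be a resolution and $\psi:Z\to\bP^1$ a fibration with general fiber $G$. We freely replace $Z$ by higher models. A divisor over $X$ is \emph{horizontal} if it dominates $\bP^1$.

\begin{defn}
An effective $\bQ$-divisor $\Theta$ on $Z$ has \emph{width} $k$ if $L-\Theta-kG$ is nef.
\end{defn}

A divisor of width $k$ also has every smaller width. Convex combinations of divisors have the corresponding combinations of widths.

\begin{lem}\label{lem:pencil}
\begin{enumerate}
\item If $\Theta$ has width $k>2$, then $\ord_E\Theta>A(E)$ for some horizontal $E$.
\item For every rational $0<k<2S_X(G)$ there is $\Theta$ of width $k$ such that $\ord_E\Theta\leq S_X(E)$ for all $E$.
\item If $\Theta$ and $\Theta'$ have width $k$, then on a higher model there is $\Theta''$ of width $k$ with $\Theta''\leq\Theta$ and $\Theta''\leq\Theta'$.
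\item If $L-\ell G$ is $\bQ$-effective with $\ell>0$, then $S_X(G)\geq\ell/4$. The inequality is strict if $L^2\cdot(L-\ell G)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose not. On a log resolution put $D=\lceil K_{Z/X}-(1-\epsilon)\Theta\rceil$. For small $\epsilon$ the class $L-(1-\epsilon)\Theta-2G$ is nef and big, so $H^1(Z,D-2G)=0$ by Kawamata--Viehweg vanishing. The horizontal part of $D$ is effective. Hence $\psi_*\cO(D)$ is a non-zero vector bundle whose twist by $\cO(-2)$ has no $H^1$, and $h^0(Z,D)\geq2$. This is impossible, since the positive part of $D$ is exceptional over $X$.

(2) Let $G_0,G_1$ be two general fibers. By \cite[Lemma 3.1]{AZ22} there is an $m$-basis type divisor $D_m\sim_\bQ L$ compatible with both. Then $\ord_{G_i}D_m\to S_X(G)$. Fix a small $\epsilon>0$. By \cite[Corollary 3.6]{BJ20}, for large $m$ we have $(1-\epsilon)\ord_ED_m\leq S_X(E)$ for all $E$. Take $\Theta=(1-\epsilon)D_m-\frac k2(G_0+G_1)$.

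(3) Principalize the ideal $\cO(-m\Theta)+\cO(-m\Theta')$, and let $m\Theta''$ be its divisor. Then $\Theta-\Theta''$ and $\Theta'-\Theta''$ are effective and disjoint. Every curve meets one of them non-negatively, so $L-\Theta''-kG$ is nef.

(4) We have $\vol(L-sG)\geq V(1-s/\ell)^3$. Siu's inequality $\vol(L-sG)\geq V-3sL^2\cdot G$ improves this for small $s$ when $\ell L^2\cdot G<V$.
\end{proof}

\subsection{Results on surfaces}

\begin{lem}\label{lem:surf}
Let $M$ be a smooth projective surface.
\begin{enumerate}
\item Suppose that $M$ is rational and $-K_M$ is effective. Let $C$ be nef and big, with no fixed component in $|C|$. Then $h^1(C)\leq1$. If $-K_M\cdot C\geq2$, then $h^1(C)=0$ and $|C|$ is base point free.
\item Suppose that $M$ is rational, and let $C$ be a smooth nef curve of genus $\gamma\geq1$. Then $C^2\leq4\gamma+4$, unless $C$ is the pullback of a cubic under a birational morphism to $\bP^2$.
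\item Let $M\to\Gamma$ be a fibration over a curve of genus $\gamma$. Let $B\in|-K_M|$ have reduced horizontal part. Then the number of fibers containing a non-klt center of $(M,B)$ is at most $2-2\gamma$. In particular $\gamma\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is contained in \cite[Theorem III.1]{Har97}.

Part (2) is due to Hartshorne \cite{Har69}, and we recall the argument. Contract $(-1)$-curves disjoint from $C$ until none is left. The effective divisor $K_M+C$ is then nef, so $0\leq(K_M+C)^2=K_M^2+4\gamma-4-C^2$. Finally, $K_M^2\leq8$ unless $M=\bP^2$.

Part (3) follows from the canonical bundle formula \cite{FG14}. The moduli part is nef. The discriminant is effective, with coefficient at least $1$ at each fiber in question.
\end{proof}

The next lemma is a form of the retraction of a curve onto its essential skeleton \cite{MN15}. It holds over any algebraically closed field of characteristic zero.

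\begin{lem}\label{lem:retract}
Let $u:G\to(T,0)$ be a projective fibration from a smooth surface to a germ of a smooth curve. Let $B$ be an integral divisor with $K_G+B\sim0$, whose horizontal part $B^h$ is reduced and effective, possibly zero. For a prime divisor $E$ over $G$ lying above $0$, put $m_E=\ord_E(u^*0)$. Let $\mu=\inf_EA_{G,B}(E)/m_E$.
\begin{enumerate}
\item If $B^h\neq0$, then $\mu\in\frac12\bZ$.
\item Let $P$ be a $u$-nef $\bQ$-divisor with effective horizontal part and degree less than $1$ on the fibers. If some $E$ above $0$ satisfies $A_{G,B}(E)+\ord_EP<0$, then so does some $E$ that computes $\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Pull back $K_G+B$, $P$ and $u^*0$ under a blow-up or a finite base change. This does not change the ratios $A_{G,B}(E)/m_E$ and $\ord_E(P)/m_E$.

(1) After a base change $T'\to T$ of degree at most $2$, the generic fiber is $(\bP^1,0+\infty)$. The pair is then crepant birational to $\bP^1\times T'$, with boundary the two sections plus an integral multiple of the central fiber.

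(2) By semistable reduction we may assume that the central fiber is reduced with simple normal crossings and contains $E$, and that $B^h$ is a disjoint union of sections.

Suppose that $K_G+B^h$ is not $u$-nef. It has degree $0$ on the fibers, so there is a $(-1)$-curve $E_1$ in the central fiber disjoint from $B^h$. This curve meets the rest of the fiber in one point, lying on a component $E_2$. From $(K_G+B)\cdot E_1=0$ and $P\cdot E_1<1$ we get
\[
A_{G,B}(E_2)=A_{G,B}(E_1)-1,\qquad \ord_{E_2}P<\ord_{E_1}P+1 .
\]
So if $E_1$ satisfies the inequality in (2), then $E_2$ does. Contract $E_1$, push forward $B$ and $P$, and repeat.

At the end $K_G+B^h$ is numerically trivial, so $B-B^h$ is a multiple of the central fiber. Every remaining component computes $\mu$, and one of them satisfies the inequality.
\end{proof}

\subsection{K-moduli and CM line bundles}\label{sec:Kfacts}
We use the following facts about the spaces defined in the introduction.
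\begin{enumerate}
\item[(K1)] There are finitely many walls $c_0<c_1<\dots<c_k=1$, and $\osM_c$ is constant between consecutive walls. For $0<j<k$ there are open immersions $\osM_{c_j\pm\epsilon}\hookrightarrow\osM_{c_j}$, which induce projective birational morphisms $\ofM_{c_j\pm\epsilon}\to\ofM_{c_j}$ \cite[Theorem 1.2]{ADL19}.
\item[(K2)] The log CM line bundle with coefficient $c$ is a positive multiple of $D(c):=c\lambda+(1-c)\DK$. It descends to an ample class on $\ofM_c$. Between walls, $\lambda$ and $\DK$ descend separately. These descents are compatible with the morphisms in (K1). See \cite[Proposition 3.35 and Theorem 3.36]{ADL19} and \cite{XZ20}.
\item[(K3)] Every pair in $\osM_c$ has $S\in|-K_X|$. The stack is open in the bundle of anticanonical systems over the stack of degenerations $X$ \cite[Lemma 2.20]{ADL21}.
\item[(K4)] A plt pair is K-stable for all $c$ close to $1$ \cite[Theorem 2.10]{ADL21}. By linearity of \eqref{eq:FL}, a plt pair that is K-semistable at $c$ is K-stable at every $c'\in(c,1)$.
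\end{enumerate}

\section{Anticanonical systems of K-semistable degenerations}\label{sec:Gor}

In this section, we prove Theorem \ref{main:Gor}. Let $X$ satisfy its hypotheses, and \emph{assume that $X$ is not Gorenstein}. Write $V=2g-2$, so that $g\geq8$. The smoothing and Kawamata--Viehweg vanishing give $h^0(X,-K_X)=\chi(X,-K_X)=g+2$.

\subsection{Bad divisors and the terminal model}
For a prime divisor $E$ over $X$, let $b(E)$ be the least order of vanishing along $E$ of a member of $|-K_X|$. Then $A(E)-b(E)$ is an integer, because $K_X+S'\sim0$ for every member $S'$. By \eqref{eq:FL},
\begin{equation}\label{eq:H}
A(E)\geq c\,b(E)+(1-c)S_X(E).
\end{equation}
We call $E$ \emph{bad} if $A(E)\leq b(E)$. It follows from \eqref{eq:H} that
\begin{equation}\label{eq:bad}
S_X(E)\leq A(E)\leq b(E)\qquad\text{for every bad }E.
\end{equation}

\begin{lem}\label{lem:E0}
There is a bad divisor $E_0$ with $A(E_0)<1$. It satisfies $T_X(E_0)<b(E_0)+3$.
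\end{lem}

\begin{proof}
Suppose that $X$ is canonical. Reid's formula \cite[\S10]{Rei87} reads
\[
\chi(X,-K_X)=\tfrac12V+3-\sum\frac{b_i(r_i-b_i)}{2r_i},
\]
with the sum taken over the basket of a crepant terminalization. So the basket is empty, the terminalization is Gorenstein, and hence so is $X$. This contradicts our assumption.

Thus some $E_0$ has $A(E_0)<1$. It is bad because $A(E_0)-b(E_0)$ is an integer. Finally, $T_X(E_0)\leq4S_X(E_0)\leq4A(E_0)<b(E_0)+3$.
\end{proof}

\begin{prop}\label{prop:model}
There is a projective birational morphism $\pi:Y\to X$, with $Y$ terminal and $\bQ$-factorial, that has the following properties. Let $|M|$ be the transform of the movable part of $|-K_X|$. Put
\[
F=\sum_{E\subset Y}b(E)E,\qquad B=\sum_{E\subset Y}(1-A(E)+b(E))E,
\]
so that $L\sim_\bQ M+F$ and $K_Y+M+B\sim0$.
\begin{enumerate}
\item The system $|M|$ has finite base locus. Its general member is smooth and lies in the smooth locus of $Y$. In particular $M$ is nef and Cartier.
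\item The divisor $B$ is integral, effective and non-zero, and $-B$ is $\pi$-nef.
\item If $|M|$ is base point free, then $\ord_EF=b(E)$ and $A_{Y,B}(E)=A(E)-b(E)$ for all $E$ over $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a resolution on which the movable part is free, and choose general members $M_1,M_2,M_3$. Run the MMP over $X$ for the terminal pair with boundary $\frac13\sum M_i$. The output $(Y,|M|)$ is terminal, and $K_Y+M$ is $\pi$-nef.

Property (1) holds for every terminal movable pair in dimension three \cite[Lemma 1.22]{Ale94}. Since $\pi_*B\geq0$, the negativity lemma gives $B\geq0$. For every $E$ we have
\[
A(E)-b(E)=A_{Y,B}(E)-\ord_E|M|.
\]
This proves (3). It also shows $B\neq0$, since otherwise there would be no bad divisor.
\end{proof}

Note that $Y$ is rationally connected, $h^0(Y,M)=g+2$, and every component of $B$ is bad.

\subsection{Images of dimension three}

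\begin{prop}\label{prop:notbig}
We have $M^3=0$.
\end{prop}

\begin{proof}
Suppose that $d:=M^3>0$. For a component $E$ of $B$ we have $\vol(L-b(E)E)\geq d$. So \eqref{eq:bad} and Lemma \ref{lem:convex}(1) give
\begin{equation}\label{eq:Grun}
d\leq\tfrac{37}{64}V.
\end{equation}

Let $M$ also denote a general member, and put $C=M|_M$. Vanishing and duality show that $M$ is connected, $h^1(\cO_M)=0$, and $h^2(\cO_M)=h^0(Y,-B)=0$. Since $-K_M\sim B|_M$ is effective, $M$ is rational.

We have $h^0(M,C)=g+1$. Riemann--Roch and Lemma \ref{lem:surf}(1) give
\[
-K_M\cdot C=2g-2h^1(C)-d\geq V-d>2 .
\]
Hence $h^1(C)=0$, and $|C|$ and $|M|$ are base point free. A general $C$ has genus $\gamma=d-g+1$, and \eqref{eq:Grun} becomes $32\gamma\leq5(g-1)$. If $\gamma\geq2$, Lemma \ref{lem:surf}(2) gives $g-1\leq3\gamma+4$, so $17\gamma\leq20$, which is absurd. Thus $\gamma\leq1$.

Let $W\subset\bP^{g+1}$ be the image of $Y$, with hyperplane class $H$. Its degree is at least $g-1$, while $d\leq g$, so $Y\to W$ is birational. Let $B_W$ be the pushforward of $B$. In both cases below $W$ is normal, and $K_Y+B\sim-M$ is the pullback of $K_W+B_W$. So the bad divisors are the non-klt places of $(W,B_W)$. By \eqref{eq:bad} and Lemma \ref{lem:convex}(2),
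\begin{equation}\label{eq:test}
\text{no bad $E$ has area greater than $V/4$ at $b(E)+1$.}
\end{equation}

\textbf{Case 1: $\gamma=1$.}
Then $d=g\geq8$, and $W$ is a normal del Pezzo threefold with $-K_W\sim2H$. Thus $B_W$ is a hyperplane section. By Fujita's classification \cite[\S\S6--9]{Fuj90}, a normal del Pezzo threefold of degree at least $8$ is either $(\bP^3,\cO(2))$ or a cone over its general hyperplane section.

Suppose that $W$ is a cone and $B_W$ contains the vertex. The blow-up of the vertex is crepant, so its exceptional divisor $E$ is bad. The sections pulled back from the base of the cone show that $E$ has area at least $d$ at $b(E)+1$. This contradicts \eqref{eq:test}.

In the remaining cases $B_W$ has a component $E$ with $H\sim\tau E$, where $\tau\in\{1,2\}$. It has area at least $d/\tau$ at $b(E)$. Moreover $\vol(L-(b(E)+s)E)\geq d(1-s/\tau)^3$ for $0\leq s\leq\tau$. Lemma \ref{lem:convex}(2) gives
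\[
V\,(S_X(E)-b(E))\geq\frac{\tau d}4-\frac{\tau(V-d)^2}{4d}>0,
\]
which contradicts \eqref{eq:bad}.

\textbf{Case 2: $\gamma=0$.}
Then $d=V/2\geq7$ and $W$ has minimal degree. So $W$ is the image of the projective bundle $\bP$ of
\[
\mathcal E=\cO(\ell_0)\oplus\cO(\ell_1)\oplus\cO(\ell_2)
\]
over $\bP^1$, where $0\leq\ell_0\leq\ell_1\leq\ell_2$ and $\sum\ell_i=d$. Let $B_\bP$ be the crepant pullback of $B_W$. It is effective. Indeed, $\bP\to W$ contracts a divisor only if $\ell_1=0$, and then $W$ is $\bQ$-factorial and this divisor has log discrepancy $2/d<1$.

Let $f$ be a fiber, and let $x_i\in H^0(H-\ell_if)$ be the coordinates. Then $B_\bP\in|2H-(d-2)f|$. In its equation, the coefficient of $x_ix_j$ is a binary form of degree $\ell_i+\ell_j-d+2$. We claim that $B_\bP$ has multiplicity at least $2$ along a section $\Sigma$ with $H\cdot\Sigma<d/2$.

If $\ell_1\geq3$, the equation does not involve $x_0$. We take $\Sigma=\{x_1=x_2=0\}$, of degree $\ell_0\leq d/3$.

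If $\ell_1\leq2$, the equation has the form $x_2(p_0x_0+p_1x_1+p_2x_2)$. When $p_0=p_1=0$ we take the same $\Sigma$. Otherwise the curve $\{x_2=p_0x_0+p_1x_1=0\}$ has degree $2$, and we take its horizontal component. This proves the claim.

The exceptional divisor $E$ of the blow-up of $\Sigma$ is therefore bad. The kernel $\mathcal K$ of $\mathcal E\to\cO_\Sigma(H)$ has rank $2$ and degree $d-H\cdot\Sigma>V/4$. Non-zero sections of $\mathrm{Sym}^m\mathcal K$ vanish along $\Sigma$ to order exactly $m$. By Riemann--Roch, $E$ has area at least $\deg\mathcal K$ at $b(E)+1$. This contradicts \eqref{eq:test}.
\end{proof}

\subsection{Images of smaller dimension}
Since $M^3=0$ and the base locus is finite, $|M|$ is base point free. Let $\phi:Y\to W$ be the Stein factorization of the map it defines, and write $M=\phi^*H$.

We first record a consequence of \eqref{eq:H}. Suppose that $F$ has width $\ell_0$ for some pencil with fiber $G$. If $\Theta$ is as in Lemma \ref{lem:pencil}(2), then $cF+(1-c)\Theta$ has order at most $A(E)$ along every $E$. So Lemma \ref{lem:pencil}(1) gives
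\begin{equation}\label{eq:width}
c\,\ell_0+2(1-c)S_X(G)\leq2 .
\end{equation}
If $W$ is a curve, then $M\sim(g+1)G$. In that case $F$ has width $g+1$ and $S_X(G)\geq(g+1)/4$, which contradicts \eqref{eq:width}.

So $W$ is a normal rational surface, and $H^2\geq g$. Let $\kappa$ be the degree of $L$ on a general fiber of $\phi$. From $V\geq L\cdot M^2=\kappa H^2$ we get
\begin{equation}\label{eq:kappa}
\kappa<2 .
\end{equation}

\begin{lem}\label{lem:horizontal}
Let $\gamma$ be the genus of a general $\Gamma\in|H|$.
\begin{enumerate}
\item A bad divisor $E$ that dominates $W$ has $A(E)=b(E)$.
\item We have $\gamma\leq1$. If a bad divisor dominates a curve $\Gamma'\subset W$, then $H\cdot\Gamma'\leq2-2\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $E$ has area at least $H^2\geq g$ at $b(E)$. So the integer $b(E)-A(E)\geq0$ is at most $b(E)-S_X(E)\leq V/4g<1$.

Thus the part of $B$ that dominates $W$ is reduced. Part (2) follows from Lemma \ref{lem:surf}(3), applied to $\phi^{-1}(\Gamma)\to\Gamma$ and the restriction of $B$.
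\end{proof}

\begin{prop}\label{prop:genus0}
We have $\gamma=0$.
\end{prop}

\begin{proof}
Suppose that $\gamma=1$. Then $H^2=h^0(\Gamma,H)=g+1\geq9$. Lemma \ref{lem:surf}(2), applied on a resolution, gives $(W,H)=(\bP^2,\cO(3))$. So $K_Y+B\sim\phi^*K_{\bP^2}$.

The center of $E_0$ on $W$ is not a curve, by Lemma \ref{lem:horizontal}(2). It is not a point, since a triple line through that point would violate Lemma \ref{lem:E0}. Hence $E_0$ is a component of $B$ with coefficient $1$, and it dominates $W$.

Let $\widetilde E$ be the minimal resolution of the normalization of $E_0$. Adjunction shows that $\phi^*K_{\bP^2}-K_{\widetilde E}$ is represented by an effective different. The opposite class is represented by the ramification divisor. So both vanish, and $\widetilde E\cong\bP^2$. It follows that $(Y,B)$ is plt near $E_0$, that $E_0\cong\bP^2$ has trivial different, and that $E_0$ is a connected component of $B$.

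Since $A(E_0)<1$, the divisor $E_0$ is contracted to a point $x\in X$. As $-B$ is $\pi$-nef, we have $\pi^{-1}(x)=E_0$ by \cite[Lemma 3.39]{KM98}. Write $-E_0|_{E_0}\equiv\cO(k)$. Here $k$ is an integer because $Y$ is smooth in codimension two, and $k>0$ by the negativity lemma. So near $x$ the morphism $\pi$ is a plt blow-up, and $3/k=A(E_0)<1$.

Such a blow-up degenerates $x\in X$ to the cone over $(\bP^2,\cO(k))$ \cite[\S2.4]{LX20}. This cone is the singularity $\frac1k(1,1,1)$, which is rigid \cite{Sch71}. Hence $x\in X$ is this singularity, and $X$ is not smoothable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:Gor}]
A Gorenstein klt variety is canonical, so it remains to reach a contradiction when $\gamma=0$.

In this case $H^2=g\geq8$, and $W$ is a surface of minimal degree. So it is the image of a Hirzebruch surface $\mathbb F_n$, with negative section $\sigma$ and fiber $f$, under $H=\sigma+\ell f$. Put $\ell_0=\ell-n\geq0$, so that $\ell_0+\ell=g$.

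We work on a resolution of $Y$ that maps to $\mathbb F_n$, with the pencil $G$ given by the ruling. We also write $\sigma$ for its pullback. Then $F$ has width $\ell_0$, and $F+\sigma$ has width $\ell$. By Lemma \ref{lem:pencil}(4), $S_X(G)\geq\ell/4$, with strict inequality if $n=0$. Hence $S_X(G)>1$, and \eqref{eq:width} forces $\ell_0\leq1$. Thus $\ell\geq7$.

The function
\[
w(\theta)=(1-\theta)\ell_0+\theta\ell/2
\]
is increasing, and $w(\frac12)\geq2$. Since $w(1-c)\leq2$ by \eqref{eq:width}, we have $1-c\leq\frac12$.

Consider the geometric generic fiber of the pencil. It is fibered over the corresponding fiber of $\mathbb F_n$, on which $\sigma$ marks a point. By Lemma \ref{lem:horizontal}(1), we can apply Lemma \ref{lem:retract} at this point to the crepant pullback of $B$. Its invariant is
\[
\mu=\inf\Big\{\frac{A(E)-b(E)}{\ord_E\sigma}\ :\ E\text{ dominates }\sigma\Big\}.
\]

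\textbf{Step 1: $\mu\leq0$.}
A horizontal curve $\Gamma'\neq\sigma$ in $\mathbb F_n$ has $H\cdot\Gamma'\geq\ell$. So by Lemma \ref{lem:horizontal}(2), a horizontal bad divisor dominates either $\sigma$ or $W$.

The divisor $E_0$ is horizontal, since otherwise a member $\sigma+\ell f$ of $|H|$ would violate Lemma \ref{lem:E0}. If $E_0$ dominates $\sigma$, we are done. If it dominates $W$, then $\mu\in\frac12\bZ$ by Lemma \ref{lem:retract}(1), and it suffices to show $\mu<\frac12$.

The divisor $F+\frac12\sigma$ has width $g/2>2$. So some horizontal $E$ satisfies $A(E)-b(E)<\frac12\ord_E\sigma$. If $\ord_E\sigma=0$, then $E$ is bad and dominates $W$, and $A(E)<b(E)$ contradicts Lemma \ref{lem:horizontal}(1). Thus $E$ dominates $\sigma$, and $\mu<\frac12$.

\textbf{Step 2: the contradiction.}
By \eqref{eq:kappa} we can choose a rational $\theta\in(\frac12,1)$ with $\theta\kappa<1$. Since $w(\theta)>2$, there is a rational $k<\ell/2$ with $(1-\theta)\ell_0+\theta k>2$. Lemma \ref{lem:pencil}(2) and (3) give $\Theta$ of width $k$ such that
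\[
\Theta\leq F+\sigma,\qquad \ord_E\Theta\leq S_X(E)\quad\text{for all }E.
\]
Put $P=\theta(F-\Theta)$. The divisor $F-P=(1-\theta)F+\theta\Theta$ has width greater than $2$. So some horizontal $E$ satisfies
\begin{equation}\label{eq:star}
A(E)-b(E)+\ord_EP<0 .
\end{equation}
No bad divisor satisfies \eqref{eq:star}. Indeed, for bad $E$ we use $\theta\geq1-c$, \eqref{eq:bad} and \eqref{eq:H} to get
\[
\ord_E(F-P)\leq(1-\theta)b(E)+\theta S_X(E)\leq c\,b(E)+(1-c)S_X(E)\leq A(E).
\]
Hence $\ord_EP<0$ in \eqref{eq:star}. As $P\geq-\theta\sigma$, the divisor $E$ dominates $\sigma$.

Now $P$ is nef over $\mathbb F_n$, because it is numerically equivalent over $\mathbb F_n$ to $\theta(L-\Theta-kG)$. Its degree on a general fiber is at most $\theta\kappa<1$, and the part of it that dominates $\mathbb F_n$ is effective. By Lemma \ref{lem:retract}(2), some divisor computing $\mu$ satisfies \eqref{eq:star}. That divisor is bad by Step 1, a contradiction.
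\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

In this section, we deduce Theorems \ref{main:Kmod}, \ref{main:HKL} and \ref{main:six}. An open subset is \emph{big} if its complement has codimension at least two.

\subsection{Section rings}

\begin{prop}\label{prop:big}
Assume that $V\geq14$ and that $c\in(c_0,1)$ is not a wall. Then the plt pairs form a big open subset of $\ofM_c$. It embeds as an open subset of $\ofM_{c'}$ for every $c'\in(c,1)$.
\end{prop}

\begin{proof}
By (K1) and (K4), the plt pairs in $\osM_c$ are K-stable at $c$ and at every larger coefficient. So they form a saturated open substack, and the second statement follows.

By Theorem \ref{main:Gor}, every $X$ that occurs is Gorenstein canonical. For such a Fano threefold, a general $S\in|-K_X|$ gives a plt pair (the general elephant theorem of Shokurov and Reid; see \cite[Theorem 5.1]{Kaw00}). If $X$ is smooth, then $-K_X$ is very ample, since all the exceptions have $V\leq12$ \cite{IP99}. A general pencil in $|-K_X|$ is then a Lefschetz pencil.

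So the non-plt divisors have codimension at least one in every $|-K_X|$, and at least two for general $X$. By (K3), the non-plt locus has codimension at least two in the irreducible stack $\osM_c$. The preimage of a divisor in the good moduli space has a component of codimension one, so it contains plt pairs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:Kmod}]
Part (1) is Theorem \ref{main:Gor}, and part (3) follows from Proposition \ref{prop:big}.

For (2), let $\mathfrak M_j$ be the K-moduli space for the interval $(c_j,c_{j+1})$. Let $j\geq1$ and $c\leq c_j$. Take a common resolution $p:Z\to\mathfrak M_j$ and $q:Z\to\mathfrak M_{j-1}$. The classes $D(c)$ on the two spaces are identified on the plt locus of $\mathfrak M_{j-1}$, which is big. Hence
\[
p^*D(c)=q^*D(c)+\Xi
\]
with $\Xi$ exceptional for $q$. By (K2), on $\mathfrak M_j$ the class $D(c_j)$ is trivial over $\ofM_{c_j}$, and $D(c_j+\epsilon)$ is ample. So $-D(c)$ is nef over $\ofM_{c_j}$, and $-\Xi$ is $q$-nef. The negativity lemma gives $\Xi\geq0$. Therefore
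\[
R(\mathfrak M_j,D(c))=R(\mathfrak M_{j-1},D(c)).
\]

Since $\sP$ is big in $\mathfrak M_{k-1}$, induction gives $R(\sP,D(c))=R(\mathfrak M_i,D(c))$ for $c\in[c_i,c_{i+1})$ with $c>c_0$. On $\mathfrak M_i$, the class $D(c)$ is the pullback of the ample CM class of $\ofM_c$. This proves (2). Optimality is Proposition \ref{prop:twelve} below.
\end{proof}

\begin{prop}\label{prop:twelve}
Consider the products of $\bP^1$ with del Pezzo surfaces of degree $2$. For every $c\in(0,1)\cap\bQ$, the pairs with $X$ not Gorenstein contain a divisor of $\ofM_c$. For $c$ close to $1$, the ring $R(\sP,D(c))$ is strictly larger than $R(\ofM_c,D(c))$.
\end{prop}

\begin{proof}
Let $Z=\{xy=f_8(u_0,u_1)\}\subset\bP(1,1,4,4)$ with $f_8$ general. It has two singular points of type $\frac14(1,1)$, and it is a K-polystable degeneration of del Pezzo surfaces of degree $2$ \cite{OSS16}. Hence $X=\bP^1\times Z$ is K-polystable \cite{Zhu20}.

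The members of $|-K_X|$ are pulled back from curves of bidegree $(2,2)$ on $\bP^1\times\bP^1$. Let $S$ be a general one. On the product of $\bP^1$ with the minimal resolution of $Z$, its crepant pullback is a reduced simple normal crossing divisor that contains both exceptional divisors. So $(X,S)$ is lc and not plt, and $(X,cS)$ is K-semistable for all $c$.

A special degeneration with Futaki invariant zero at one $c\in(0,1)$ has Futaki invariant zero for all coefficients. So it comes from a one-parameter subgroup of $\mathrm{Aut}^0(X)=\mathrm{PGL}(2)\times\mathbb G_m$, and its central fiber is lc. The factor $\mathbb G_m$ preserves $S$. A subgroup with non-trivial image in $\mathrm{PGL}(2)$ sends $S$ to a non-reduced divisor. Thus $(X,cS)$ is K-polystable.

These pairs have $5+8-3=10$ moduli, while $\dim\ofM_c=6+8-3=11$. For $c$ close to $1$ we have $\sP\subset\ofM_c$, and sections with poles along this divisor are regular on $\sP$.
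\end{proof}

\subsection{The period map}
We now consider one of the four families in Theorem \ref{main:HKL}. Each has K-semistable members, so $c_0=0$. Forgetting $X$ defines a morphism $\mathfrak p:\sP\to\sF_{2d}$. It is birational. This is clear for $\bP^3$ and $Q$, and is due to Mukai for $V_5$ and $V_{22}$; see \cite[\S2]{DK18} and \cite[Theorem 1.3]{BKM25}.

\begin{lem}\label{lem:extend}
The map $\mathfrak p$ extends to a morphism $\ofM_{1-\epsilon}\to\sF_{2d}^*$ that pulls back the automorphic line bundle to $\lambda$. The preimage of $\sF_{2d}$ is $\sP$.
\end{lem}

\begin{proof}
The pairs in $\osM_{1-\epsilon}$ are klt for all coefficients less than $1$, so $(X,S)$ is lc. Consider a one-parameter smoothing $\cS$ of such a surface $S$. After base change, the lc pair $(\cS,S)$ is crepant birational to a Kulikov model. So its Hodge bundle is the canonical extension of the Hodge bundle of the smooth fibers.

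By Borel's extension theorem \cite{Bor72}, the period map is regular on a smooth alteration of $\ofM_{1-\epsilon}$. There the pullback of the automorphic bundle is also the canonical extension \cite{Mum77}, so it equals the pullback of $\lambda$. Hence the closure of the graph of $\mathfrak p$ is finite over the normal variety $\ofM_{1-\epsilon}$, and $\mathfrak p$ extends.

If $(X,S)$ maps into $\sF_{2d}$, the Kulikov model is smooth. Then $(\cS,S)$ has a single lc place, so $S$ is klt and $(X,S)$ is plt.
\end{proof}

The last step of the next proof follows Ambro's isotriviality argument for Calabi--Yau pairs \cite{Amb05}.

\begin{lem}\label{lem:finite}
The morphism $\mathfrak p$ has finite fibers.
\end{lem}

\begin{proof}
Let $(\cX,\cS)\to T$ be a family of plt pairs in $\osM_{1-\epsilon}$ over a smooth curve, with $\cS\cong S\times T$. We show that it is isotrivial. After shrinking $T$, the family has a simultaneous log resolution, and everything is topologically locally trivial. For a fiber $X$, let $\widetilde X$ be the resolution. Put $U=X\setminus S$, and let $\widetilde U=\widetilde X\setminus D$ be its preimage. We use rational cohomology.

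First, $H^3(X)\to H^3(\widetilde X)$ is zero. Indeed, specialization to a smoothing preserves cup products and $H^6$, and the smoothing has $b_3=0$. So the image is an isotropic Hodge substructure of $H^3(\widetilde X)$. As $H^1(\widetilde X)=0$, the cup product polarizes $H^3(\widetilde X)$, so the image vanishes.

Let $\mathbb T\subset H^2(S)$ be the transcendental part. Cup product with the class of the Cartier divisor $S$ maps $\mathbb T(-1)$ to the third term of the exact sequence
\[
H^3(X)\to H^3(U)\to H^4_S(X)\to H^4(X).
\]
Its image in $H^4(X)$ is zero. This is because $\mathbb T(-1)$ is irreducible with non-zero $(3,1)$-part, while $\gr^W_4H^4(X)\subset H^4(\widetilde X)$ has type $(2,2)$.

We obtain a morphism of mixed Hodge structures $\mathbb T(-1)\to H^3(\widetilde U)$, flat over $T$. It is injective, as one sees by taking the residue along a Zariski open subset of $S$. So $H^{2,0}(S)$ gives a non-zero flat section $\omega$ of
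\[
F^3H^3(\widetilde U)=H^0(K_{\widetilde X}+D)\subset H^0(K_X+S).
\]

The graded piece of the Gauss--Manin connection on $F^3$ is the connecting map of
\[
0\to\Omega^2_{\widetilde\cX/T}(\log D)\wedge dt\to\Omega^3_{\widetilde\cX}(\log D)\to\Omega^3_{\widetilde\cX/T}(\log D)\to0 .
\]
So locally on $T$ the form $\omega$ lifts to an absolute logarithmic $3$-form. On the big open set where $\cX$ and $\cS$ are smooth, the lift is the contraction of $dt\wedge\omega$ with a vector field. This field lifts $\partial_t$ and is tangent to $\cS$. It extends to the normal variety $\cX$, and its flow trivializes the family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:HKL}]
By Lemmas \ref{lem:extend} and \ref{lem:finite}, $\mathfrak p$ is finite and birational. As $\sF_{2d}$ is normal, it is an isomorphism. So (1) follows from Theorem \ref{main:Kmod}.

The morphism $\ofM_{1-\epsilon}\to\sF_{2d}^*$ is the ample model of $\lambda$, and it is small by Proposition \ref{prop:big}. Since $D(1-\epsilon)$ is ample, $\DK$ is relatively ample. This proves (2).
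\end{proof}

\subsection{K3 surfaces of degree six}
By Saint-Donat \cite{SD74}, the complement of the prime divisors $H_1,H_2,H_3$ consists of the du Val cubic sections of a smooth quadric $Q$. Since $\mathrm{Aut}(Q)=\mathrm{SO}(5)$ has no characters, the CM line bundle has a canonical trivialization there. So $\DK=\sum\beta_ih_i$.

We compute $\beta_i$ on a family over a disc whose central fiber is a very general point of $H_i$. This K3 surface has Picard rank $2$. So the family is transverse to the hyperplane over $H_i$ as soon as some period of a generator of the Hodge bundle vanishes to order exactly one.

\begin{proof}[Proof of Theorem \ref{main:six}]
\textbf{Step 1: the trigonal divisor.}
Take the quadrics $q(z_1,\dots,z_4)+\tau z_0^2=0$ and cut them with a fixed very general cubic. Integrating the logarithmic $3$-form over the vanishing sphere gives $\tau$ times a unit. Since $H_3(Q)=0$, this is a period of the K3 surface, so the family is transverse.

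For a general pencil of quadrics, the class $\DK=-\frac1{4V}(-K_{\cX/\bP^1})^4$ has degree
\[
-\tfrac1{216}(3H-f)^4(2H+f)=\tfrac58,
\]
computed on $\bP^4\times\bP^1$. The pencil has five singular members, so $\beta_3=\frac18$.

\textbf{Step 2: two valuations.}
Let $R=\bigoplus_mH^0(Q,\cO(m))$. For $i=1,2$ we choose coordinates $(u,x,y)$ on a chart $\bA^3\subset Q$, a monomial valuation $v$, and a cubic $s_0$. The first choice is the analogue of the destabilizing divisor in \cite[\S4]{ADL21}.

For $i=1$, view $Q$ as the space of binary quartics whose quadratic invariant vanishes. The monic ones are
\[
\zeta^4+6x\zeta^2+4y\zeta-3x^2,\qquad \zeta=z+u .
\]
Let $v$ have weights $(0,2,3)$, and let $s_0=y^2+4x^3$ be the cubic invariant. The coefficients in $z$ of the quartic, of its Hessian, and of its sextic covariant lie in $R_1$, $R_2$ and $R_3$. Up to scalars, their initial forms are
\[
u^l\ (l\leq4),\qquad xu^l\ (l\leq4),\qquad yu^l\ (l\leq6).
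\]

For $i=2$, write $Q=\{b_0b_2-b_1^2=a_0a_1\}$. On $b_0=1$ put $u=b_1$, $x=a_0$ and $y=a_1-a_0b_1$. Let $v$ have weights $(0,1,2)$, and let
\[
s_0=b_2a_0^2-2b_1a_0a_1+b_0a_1^2=y^2+ux^4+x^3y .
\]
The linear forms have initial forms $1,u,u^2,x,ux$. The quadrics $a_1b_0-a_0b_1$ and $a_1b_1-a_0b_2$ have initial forms $y$ and $uy$.

In both cases $v(s_0)=A(v)+1$. In both cases the smooth locus of $\{s_0=0\}$ contains a smooth affine quadric surface as an open set. For $i=1$, it is the set of quartics with a root of multiplicity exactly $3$. For $i=2$, it is the set where $(a_0,a_1)\neq0$. There we can write $(b_0,2b_1,b_2)=(a_0p_0,\,a_0p_1+a_1p_0,\,a_1p_1)$, which exhibits it as the double cover of the $(p_0,p_1)$-plane branched along $p_0p_1=1$.

\textbf{Step 3: the degenerations.}
Let $\bar s_0$ be the initial form of $s_0$. Let $S$ be the K3 surface with affine equation
\[
\bar s:=y^2+4x^3+f_8(u)x+f_{12}(u)=0\qquad\text{or}\qquad \bar s:=y^2+ux^4+\sum_{j\leq3}f_{6-j}(u)x^j=0,
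\]
where $f_n$ is very general of degree $n$. This is a very general point of $H_1$ or $H_2$. In degree $m$, its section ring has as a basis the monomials $u^lx^ay^e$ with $e\leq1$ and
\[
2a+3e\leq m,\quad l\leq4m-4a-6e\qquad\text{or}\qquad a+2e\leq m,\quad l\leq2m-a-3e .
\]
All of them are products of the initial forms in Step 2. Their products with the powers of $\bar s_0$ are linearly independent. Counting dimensions, we see that these products form a basis of $\gr_vR$. So $\gr_vR$ is finitely generated, and $\gr_vR/(\bar s)$ is the section ring of $S$.

It follows that $X_0=\Proj\gr_vR$ is a rational Gorenstein threefold that contains $S$ as a smooth anticanonical divisor. The pair $(X_0,S)$ is lc, by inversion of adjunction on the affine cone. It is plt near $S$. A non-klt center disjoint from $S$ would make $X_0$ birational to $S\times\bP^1$ \cite[Proposition 4.37]{Kol13}. So $(X_0,S)$ is plt, and $v$ defines a special test configuration of $Q$ over the $t$-line.

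Lift $\bar s$ to this test configuration. For $t\neq0$ the lift is a cubic $s_t=s_0+O(t)$ on $Q$. The Hodge bundle is generated by
\begin{equation}\label{eq:generator}
t^{v(s_0)-A(v)}\Res\frac{du\wedge dx\wedge dy}{s_t}=t\Res\frac{du\wedge dx\wedge dy}{s_t}.
\end{equation}
A nowhere vanishing algebraic $2$-form on the smooth affine quadric has non-zero period on the sphere. The sphere from Step 2 deforms to $\{s_t=0\}$, and the period of \eqref{eq:generator} on it vanishes to order exactly one. So the family is transverse.

By \cite{Fuj19}, the degree of $\DK$ on the compactified test configuration is $A(v)-S_Q(v)$. Hence $\beta_i=A(v)-S_Q(v)$. In degree $m$ the monomials above have weights $j\in[0,m]$, and each $j\geq2$ occurs $4m-2j+1$ times. So their mean weight is asymptotic to $\frac49m$. In our basis of $\gr_vR_{3k}$, the mean exponent of $\bar s_0$ is asymptotic to $k/4$. Therefore
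\[
S_Q(v)=\tfrac14v(s_0)+\tfrac34\cdot3\cdot\tfrac49=\tfrac14v(s_0)+1 .
\]
We get $\beta_1=5-\frac52=\frac52$ and $\beta_2=3-2=1$.

\textbf{Step 4: comparison with GIT.}
The du Val cubic sections form a big open subset of $|\cO_Q(3)|$. So the sections of $k\lambda$ outside $\bigcup H_i$ are the invariants of degree $k$. By \eqref{eq:generator}, these have poles of order at most $k$ along $h_1$ and $h_2$.

For $h_3$, put $\tau=t^2$ in Step 1 and rescale $z_0$ by $t$. The cubic becomes $z_0^3+O(t)$, and the Hodge bundle is generated by $\tau$ times its residue form. So the pole order along $h_3$ is at most $k$, with equality if the invariant does not vanish at $z_0^3$. Such invariants exist. Indeed, $z_0^3$ is fixed by $\mathrm{SO}(4)$, which has finite index in its normalizer, so its orbit is closed by Luna's criterion.

Hence $R(\sF_6,\lambda+\frac{1-c}c\DK)$ is the whole ring of invariants if $\frac{1-c}{8c}\geq1$, that is, if $c\leq\frac19$. In that case $\ofM_c$ is the GIT quotient by Theorem \ref{main:HKL}. Conversely, suppose that the natural map to the GIT quotient is an isomorphism. Then all the $H_i$ are contracted, so the ring contains every invariant of sufficiently divisible degree. This forces $c\leq\frac19$.
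\end{proof}

\begin{thebibliography}{KLPZ26}

\bibitem[ADL19]{ADL19} K. Ascher, K. DeVleming, Y. Liu, \emph{Wall crossing for K-moduli spaces of plane curves}, arXiv:1909.04576.

\bibitem[ADL21]{ADL21} K. Ascher, K. DeVleming, Y. Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. 232 (2023); arXiv:2108.06848.

\bibitem[Ale94]{Ale94} V. Alexeev, \emph{General elephants of $\bQ$-Fano 3-folds}, Compositio Math. 91 (1994).

\bibitem[Amb05]{Amb05} F. Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. 141 (2005).

\bibitem[AZ22]{AZ22} H. Abban, Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi 10 (2022).

\bibitem[BJ20]{BJ20} H. Blum, M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BKM25]{BKM25} A. Bayer, A. Kuznetsov, E. Macr\`i, \emph{Mukai models of Fano varieties}, preprint, 2025.

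\bibitem[Bor72]{Bor72} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972).

\bibitem[DK18]{DK18} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. 5 (2018).

\bibitem[FG14]{FG14} O. Fujino, Y. Gongyo, \emph{On the moduli b-divisors of lc-trivial fibrations}, Ann. Inst. Fourier 64 (2014).

\bibitem[Fuj90]{Fuj90} T. Fujita, \emph{Classification theories of polarized varieties}, Cambridge Univ. Press, 1990.

\bibitem[Fuj19]{Fuj19} K. Fujita, \emph{A valuative criterion for uniform K-stability of $\bQ$-Fano varieties}, J. Reine Angew. Math. 751 (2019).

\bibitem[Gr\"u60]{Gru60} B. Gr\"unbaum, \emph{Partitions of mass-distributions and of convex bodies by hyperplanes}, Pacific J. Math. 10 (1960).

\bibitem[Har69]{Har69} R. Hartshorne, \emph{Curves with high self-intersection on algebraic surfaces}, Publ. Math. IH\'ES 36 (1969).

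\bibitem[Har97]{Har97} B. Harbourne, \emph{Anticanonical rational surfaces}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem[IP99]{IP99} V. Iskovskikh, Yu. Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[Kaw00]{Kaw00} Y. Kawamata, \emph{On effective non-vanishing and base-point-freeness}, Asian J. Math. 4 (2000).

\bibitem[KLPZ26]{KLPZ26} A.-S. Kaloghiros, Y. Liu, A. Petracci, J. Zhao, \emph{The boundary of K-moduli of prime Fano threefolds of genus twelve}, arXiv:2603.29827.

\bibitem[KM98]{KM98} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Li17]{Li17} C. Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem[LM09]{LM09} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

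\bibitem[LO19]{LO19} R. Laza, K. O'Grady, \emph{Birational geometry of the moduli space of quartic K3 surfaces}, Compos. Math. 155 (2019).

\bibitem[Loo03]{Loo03} E. Looijenga, \emph{Compactifications defined by arrangements, II}, Duke Math. J. 119 (2003).

\bibitem[LX20]{LX20} C. Li, C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[LZ24]{LZ24} Y. Liu, J. Zhao, \emph{K-moduli of Fano threefolds and genus four curves}, arXiv:2403.16747.

\bibitem[MN15]{MN15} M. Musta\c{t}\u{a}, J. Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. 2 (2015).

\bibitem[Mum77]{Mum77} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem[OSS16]{OSS16} Y. Odaka, C. Spotti, S. Sun, \emph{Compact moduli spaces of del Pezzo surfaces and K\"ahler--Einstein metrics}, J. Differential Geom. 102 (2016).

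\bibitem[Rei87]{Rei87} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46, 1987.

\bibitem[Sch71]{Sch71} M. Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. 14 (1971).

\bibitem[SD74]{SD74} B. Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. 96 (1974).

\bibitem[XZ20]{XZ20} C. Xu, Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).

\bibitem[Zhu20]{Zhu20} Z. Zhuang, \emph{Product theorem for K-stability}, Adv. Math. 371 (2020).

\end{thebibliography}

\end{document}
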